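\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\E}{\mathrm E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\hi}{\mathrm{hi}}
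\newcommand{\lo}{\mathrm{lo}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dG}{d\Gamma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title{The Gross-Pitaevskii Equation in the Thermodynamic Limit,\\ at Positive Temperature and for All Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the time-dependent Gross-Pitaevskii equation from the Schr\"odinger dynamics of a dilute Bose gas in an arbitrarily large volume, at temperatures up to the order of the critical one, and for all times. The interaction is repulsive and may have a hard core. The initial state is only required to have a free energy within a constant multiple of the interaction energy from that of the ideal gas. Neither condensation nor regularity is assumed. We prove that the quantum field, observed on the scale of the healing length, converges along subsequences to a random classical field which is almost surely a global weak solution of the Gross-Pitaevskii equation on $\bR^3$, and which satisfies an energy inequality. For well-prepared data it coincides with the classical solution as long as the latter exists. In particular, we determine the nonlinear response of the interacting Gibbs state to a spatially periodic force, at every temperature below the critical one, with the thermodynamic limit taken first.
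\end{abstract}

\section{Introduction and main results}\label{s:intro}

Below a critical temperature, a dilute gas of bosons separates into a Bose-Einstein condensate and a thermal cloud. The motion of the condensate is commonly computed from the Gross-Pitaevskii equation. This is done for samples much larger than the healing length, in the presence of a macroscopic thermal cloud, and for turbulent flows such as those produced by shaking the trap \cite{NGSH}. The rigorous derivations of the equation cover a much narrower situation, in which the sample has the size of one healing length and almost all particles occupy one orbital. The goal of this paper is to derive the equation without these restrictions.

\bigskip

{\it The model.} We work on the bosonic Fock space $\cF$ over $L^2(\Lambda)$, where $\Lambda=\bR^3/L\bZ^3$ and $L\ge1$. The Hamilton operator is
\begin{equation}\label{eq:H}
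\cH_N(t)=\cK+\cV+\dG(\Phi_t),\qquad \cK=\sum_i-\Delta_{x_i},\qquad \cV=\sum_{i<k}N^2V(N(x_i-x_k)).
\end{equation}
Here $\Phi_t$ is an external potential and $\dG$ denotes second quantization. We write $\cN=\dG(1)$ and $V_N=N^2V(N\cdot)$. The parameter $N$ is the order of the {\it density}. The number of particles is of order $N|\Lambda|$, and no relation between $L$ and $N$ is imposed. After multiplying lengths by $N$, (\ref{eq:H}) describes a gas with fixed interaction $V$ at density of order $N^{-2}$. Thus $N\to\infty$ is the dilute limit, our unit of length is the healing length, and the thermodynamic limit is $L\to\infty$ at fixed $N$.

Throughout, $V:\bR^3\to[0,\infty]$ is radial and vanishes for $|x|>R_0$. It is the sum of a non-negative function in $L^3(\bR^3)$ and, possibly, a hard core, which equals $+\infty$ on a ball around the origin. We assume $V(x)\ge c_0$ for $|x|\le c_0$, for some $c_0>0$. The Hamiltonian is defined by its quadratic form, a hard core being a Dirichlet condition. The scattering length $a_0>0$ is determined by the solution of
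\[
(-2\Delta+V)f_0=0,\qquad f_0(x)=1-a_0/|x|\quad\text{for }|x|\ge R_0 .
\]

\bigskip

{\it Equilibrium properties.} At temperature $T=\theta N^{2/3}$ the critical density of the ideal gas is $N\rho_c$, where
\[
\rho_c=\zeta(3/2)\,(\theta/4\pi)^{3/2}.
\]
Suppose that the density is $N$ and that $\rho_0=1-\rho_c>0$. In the thermodynamic limit, the free energies per volume of $\cK+\cV$ and of $\cK$ are related by
\begin{equation}\label{eq:LY}
f_{\rm int}=f_{\rm ideal}+4\pi a_0N(2-\rho_0^2)+o(N).
\end{equation}
The lower bound is due to Seiringer \cite{S}. The upper bound was proved by Yin \cite{Y}, and for all non-negative, radial, compactly supported $V\in L^3$ in \cite[Theorem 1.1]{BBCD}. For $\theta=0$ it goes back to Dyson and includes hard cores \cite[Theorem 2.2]{LSSY}.

Formula (\ref{eq:LY}) identifies the natural class of initial data. By a {\it state} we mean a density matrix $\Gamma$ on $\cF$ which commutes with $\cN$. Let $\cG$ be the Gibbs state of $\cK+\cN$ at temperature $T$, and let $S(\Gamma|\cG)=\tr\Gamma(\log\Gamma-\log\cG)$. We define the {\it excess free energy}
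\begin{equation}\label{eq:FN}
F_N(\Gamma)=\frac{T\,S(\Gamma|\cG)+\tr\cV\Gamma}{N|\Lambda|}.
\end{equation}
For $T=0$, the term $TS(\Gamma|\cG)$ is replaced by $\tr(\cK+\cN)\Gamma$. The condition $F_N(\Gamma)\le D$ leaves room for a positive density of vortex lines and for sound waves of large amplitude everywhere in the sample.

\bigskip

{\it Time evolution.} For $N$ particles in a region of size one, the Gross-Pitaevskii equation was derived by Erd\H os, Schlein and Yau \cite{ESY1,ESY2} and by Pickl \cite{P}. Benedikter, de Oliveira and Schlein \cite{BOS} obtained a rate of convergence by combining Weyl operators with a Bogoliubov transformation that carries the short-range correlations. Their method led to the optimal bound on the depletion \cite{BS} and to a norm approximation \cite{COS}. A hydrodynamic limit with slowly growing coupling is studied in \cite{CSZ}. In these works the gas is completely condensed.

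Large volumes and positive temperatures have been treated for interactions of mean-field type, which produce no short-range correlations. In \cite{DFPP,PPS} the volume may grow as a power of the density. In \cite{F} the thermodynamic limit is taken first, for almost coherent initial states. The dynamics of a trapped mean-field gas with a macroscopic thermal cloud is analyzed in \cite{CDS}. We are not aware of an earlier derivation of the Gross-Pitaevskii dynamics for general states with bounded $F_N$.

\bigskip

{\it Statistical solutions.} A state with bounded $F_N$ need not be close to any one condensate wave function. If it is, instabilities can destroy this property in times of order $\log N$. Moreover, the limiting field has infinite mass and energy, and the Gross-Pitaevskii equation is not known to be well-posed for such data. In general there is therefore no reference solution around which fluctuations could be estimated. We use instead the notion of solution developed by Hopf and by Vishik and Fursikov for homogeneous turbulence \cite{H,VF}.

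Fix $D>0$. Let $\cA$ be the set of real functions $\Phi$ on $[0,\infty)\times\bR^3$ with $\|\Phi\|_{W^{2,\infty}}\le D$. It is compact in the topology of $C^1_{\rm loc}$. We write $\E$ for expectations. For a random function $k$ on $\bR^3$ with translation invariant law, we put $\bE k=\E\int_{[0,1]^3}k\,dx$, and we set
\[
\cE(u)=\bE\left[|\nabla u|^2+|u|^2+4\pi a_0\big(|u|^4+4\rho_c|u|^2+2\rho_c^2\big)\right].
\]
A {\it homogeneous statistical solution} is a random pair $(\Phi,u)\in\cA\times C([0,\infty);H^{-1}_{\rm loc}(\bR^3))$ with three properties. Its law is invariant under spatial translations. The function $t\mapsto\cE(u_t)$ is locally bounded. Almost surely,
\begin{equation}\label{eq:GP}
i\partial_tu_t=-\Delta u_t+\Phi_tu_t+8\pi a_0\big(|u_t|^2+2\rho_c\big)u_t
\end{equation}
in the sense of distributions. The term $2\rho_c$ is the mean field of the thermal cloud, including exchange. It only changes the global phase.

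\bigskip

{\it The main theorem.} We observe the gas around a point $z$ chosen uniformly in $\Lambda$, and we write $\Av_z=|\Lambda|^{-1}\int_\Lambda dz$. For $h\in C_c^\infty(\bR^3)$, let $h_z$ be the periodization of $h(\cdot-z)$. The distribution of the rescaled field $a_x/\sqrt N$ is encoded in the Weyl operators
\[
W(h)=\exp\big(i(a(h)+a^*(h))/\sqrt N\big).
\]

\begin{thm}\label{thm:main}
Let $L_N\ge1$ be arbitrary, let $T_N\ge0$ with $T_N/N^{2/3}\to\theta\in[0,\infty)$, and let $\Phi_N\in\cA$ be $L_N$-periodic in space. Let $\Gamma_N$ be states with $F_N(\Gamma_N)\le D$, and let $\Gamma_{N,t}$ be their evolution under (\ref{eq:H}). Then every sequence $N\to\infty$ has a subsequence for which there is a homogeneous statistical solution $(\Phi,u)$ with the following properties.
\begin{itemize}
\item[(i)] Convergence. For all $t\ge0$, $h\in C_c^\infty(\bR^3)$ and $\chi\in C(\cA)$,
\begin{equation}\label{eq:conv}
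\lim_N\ \Av_z\,\chi\big(\Phi_N(\cdot,\cdot+z)\big)\,\tr\Gamma_{N,t}W(h_z)=\E\big[\chi(\Phi)\,e^{2i\Re\la h,u_t\ra}\big].
\end{equation}
\item[(ii)] Mass and energy. For all $t\ge0$ we have $\bE|u_t|^2+\rho_c=\lim_N\tr\cN\Gamma_N/(N|\Lambda|)$ and
\begin{equation}\label{eq:en}
\cE(u_t)+\bE\,\Phi_t|u_t|^2\le\lim_NF_N(\Gamma_N)+\bE\,\Phi_0|u_0|^2+\int_0^t\bE\,\dot\Phi_s|u_s|^2\,ds .
\end{equation}
\item[(iii)] Uniqueness. Assume that $\lim_NF_N(\Gamma_N)=\cE(u_0)$. Let $\varphi$ be a $C^2$ solution of (\ref{eq:GP}) on $[0,\tau]\times\bR^3$ with $\varphi_0=u_0$. Assume that $\varphi$ is a measurable, translation covariant function of $(\Phi,u_0)$, with $C^2$ norm bounded by a deterministic constant. Then $u=\varphi$ on $[0,\tau]$ almost surely.
\end{itemize}
\end{thm}

As an application, we let an external force act on the gas in thermal equilibrium. No subsequence is needed here.

\begin{thm}\label{thm:gibbs}
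Let $T=\theta N^{2/3}$ with $\rho_0=1-\rho_c>0$. If $\theta>0$, assume that $V$ has no hard core. Let $\Phi$ be smooth and $\ell\bZ^3$-periodic in space, and let $L$ run through the multiples of $\ell$. Let $\Gamma$ be the canonical Gibbs state of $\cK+\cV$ with $\lfloor NL^3\rfloor$ particles (a ground state if $\theta=0$). Let $\Gamma_t$ be its evolution under (\ref{eq:H}), and put $\gamma_t(x;y)=\tr\Gamma_ta_y^*a_x$. Let $\varphi$ be the periodic solution of (\ref{eq:GP}) with $\varphi_0=\sqrt{\rho_0}$. Then, for all $t\ge0$, $d>0$ and $h\in C_c^\infty(\bR^3)$,
\begin{align}
&\lim_{N\to\infty}\limsup_{L\to\infty}\ \Av_z\int_{|y|\le d}\Big|\frac{\gamma_t(z+y;z)}N-\varphi_t(z+y)\overline{\varphi_t(z)}\Big|\,dy=0,\label{eq:g1}\\
&\lim_{N\to\infty}\limsup_{L\to\infty}\ \Av_z\Big|\int_\Lambda h_z(x)\Big(\frac{\gamma_t(x;x)}N-\rho_c-|\varphi_t(x)|^2\Big)dx\Big|=0.\label{eq:g2}
\end{align}
\end{thm}

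{\it Remarks.}
\begin{itemize}
\item[(i)] No correlation structure has to be inserted in the initial data. If $V$ has no hard core, one may shift $\cG$ by $a_x\mapsto a_x+\sqrt N\phi_N(x)$ and average over the phase. The resulting state has bounded $F_N$ for every $\phi_N$ with $\Av(|\nabla\phi_N|^2+|\phi_N|^4)\le C$.
\item[(ii)] If $\Phi_N$ stops changing after a fixed time, then $F_N(\Gamma_{N,t})$ is bounded uniformly in $t$, by (\ref{eq:bal}) below. Theorem \ref{thm:main} can then be applied to $\Gamma_{N,t_N}$ for {\it any} sequence of times $t_N$. The local motion is governed by (\ref{eq:GP}) however long the gas has evolved.
\item[(iii)] Theorem \ref{thm:main} is a result of the same type as the derivation of Leray solutions from the Boltzmann equation \cite{GS}, and it has similar limitations. We obtain no rate. Outside the setting of part (iii) we do not prove uniqueness, and we identify the distribution of the quantum field only at one time at a time.
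\item[(iv)] Statement (\ref{eq:g1}) expresses condensation over any fixed number of healing lengths. Long-range order across the whole sample, for which see \cite{O}, is neither used nor claimed. Hard cores are excluded for $\theta>0$ in Theorem \ref{thm:gibbs} only because we quote the upper bound in (\ref{eq:LY}).
\end{itemize}

{\it Ideas of the proof.} There are two main steps. The first is an approximate equation of motion for $W(h)$ which holds in every state of bounded excess free energy. In \cite{BOS} the correlations are put into the state. Here we have no ansatz for the state, so we put them into the generator of the Weyl operator: a particle is created together with its Jastrow factor. Correlated test functions also appear in \cite{ESY2,P}. All our errors are linear in the local energy and can be averaged over $z$. This is why the volume plays no role.

The second step closes the equation. For $\theta>0$ the kinetic energy per volume is of order $N^{5/3}$, far above the scale $N$ that has to be resolved. We measure the state in the basis of coherent states and apply Talagrand's transport inequality \cite{T} to the outcome. This writes the measured field as the sum of the Gaussian field of the ideal gas and a slowly varying field, which is the condensate.

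Several ingredients are taken from earlier work. Coherent-state symbols and relative entropy are combined in \cite{LNR}. The splitting into a Gaussian and a regular part is familiar from \cite{BG}. The use of only the high-momentum kinetic energy in Dyson's lemma goes back to \cite{LSS,S}, and Lemma \ref{lm:contact} is in the spirit of \cite{CM}. Liouville equations for Wigner measures were used in mean-field limits by Ammari and Nier \cite{AN}, and for Hartree dynamics near equilibrium in \cite{NZZ}.

\section{Operators on the Fock space}\label{s:fock}

We may assume $T\ge N^{1/3}$. Indeed, $TS(\Gamma|\cG)=\tr(\cK+\cN)\Gamma-TS(\Gamma)+T\log\tr e^{-(\cK+\cN)/T}$. The entropy $S(\Gamma)$ and the last term are non-negative, and the last term is at most $CT^{5/2}|\Lambda|$ for $T\ge1$. Raising $T$ to $N^{1/3}$ therefore increases $F_N$ by at most $CN^{-1/6}$, and it does not change $\theta$.

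From now on $N^{1/3}\le T\le CN^{2/3}$. In Sections \ref{s:fock}--\ref{s:nonlin}, $\Gamma$ is any sequence of states with bounded $F_N$, and $\la O\ra=\tr O\Gamma$. Constants in $\lesssim$ and $o(1)$ do not depend on $L$. We often write estimates for a vector $\psi$; they extend to $\Gamma$ by the spectral decomposition. Momenta run over $(2\pi/L)\bZ^3$.

\subsection{A priori bounds}

We separate momenta slightly above the thermal scale. Put
\[
\kappa=10^{-3},\qquad r=N^{-1/3-\kappa}.
\]
Fix a radial $\vartheta\in C_c^\infty(B(0,\kappa))$ with $\vartheta\ge0$, $\hat\vartheta\ge0$ and $\hat\vartheta(0)=\int\vartheta=1$. Define
\[
q(p)=\big(1-\hat\vartheta(rp)\big)^{1/\kappa},\qquad \hat j(p)=1-q(p).
\]
Then $0\le q\le1$ and $q(p)\lesssim|rp|^{2/\kappa}$. The kernel $j$ is a fixed smooth radial function rescaled to the ball $B(0,r)$. We set $\cK_\hi=\dG(p^2q^2)$ and $\cN_\hi=\dG(q^2)$.

\begin{lemma}\label{lm:apri}
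We have $\la\cN+\cV+\cK_\hi+r^{-2}\cN_\hi\ra\lesssim N|\Lambda|$ and $\la\cK\ra\lesssim N^{5/3}|\Lambda|$.
\end{lemma}

\begin{proof}
Let $\delta\in(0,1)$ and $0\le b(p)\le(1-\delta)(1+p^2)$. Let $\cG_b$ be the Gibbs state of $\dG(1+p^2-b)$. Comparing the two partition functions gives
\begin{equation}\label{eq:split}
TS(\Gamma|\cG)\ge TS(\Gamma|\cG_b)+\la\dG(b)\ra-\sum_p\frac{b(p)}{e^{\delta(1+p^2)/T}-1}.
\end{equation}
If $b\le|p|^k$ with $k\ge0$, the sum is $\lesssim T^{(3+k)/2}|\Lambda|$. The choices $b=1/2$ and $b=p^2/2$ bound $\la\cN\ra$ and $\la\cK\ra$. Finally, take for $b$ a small multiple of $(p^2+r^{-2})q^2\lesssim p^2\min(1,|rp|)^{4/\kappa-2}$. The sum is then $\lesssim T^{5/2}(r\sqrt T)^{4/\kappa-2}|\Lambda|=o(|\Lambda|)$.
\end{proof}

For a configuration $X=(y_1,\dots,y_n)$ we write $\psi_X(x)=(a_x\psi)(X)$. The symbol $\int dX$ includes the sum over $n$. We decompose $\psi_X=\psi_X^\lo+\psi_X^\hi$ with $\psi_X^\lo=j*\psi_X$. Let $\cP_s$ be the number of ordered pairs of distinct particles at distance at most $s$. Then
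\begin{equation}\label{eq:first}
\begin{gathered}
\la\cK_\hi\ra=\int dX\,\|\nabla\psi_X^\hi\|_2^2,\qquad \la\cN_\hi\ra=\int dX\,\|\psi_X^\hi\|_2^2,\\
\la\cV\ra=\frac12\int dX\sum_{y\in X}\int V_N(x-y)|\psi_X|^2dx,\qquad \la\cP_s\ra=\int dX\sum_{y\in X}\int_{B(y,s)}|\psi_X|^2dx .
\end{gathered}
\end{equation}
Since $\|\nabla j\|_2^2\lesssim r^{-5}$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:lo}
\int dX\sum_{y\in X}\ \sup_{B(y,2r)}|\nabla\psi_X^\lo|^2\lesssim r^{-5}\la\cP_{3r}\ra .
\end{equation}
The next lemma is proved in Appendix \ref{s:pairs}.

\begin{lemma}\label{lm:pairs}
We have $\la\cP_{3r}\ra\lesssim N|\Lambda|$ and $\la\cP_{N^{-2/3}}\ra\lesssim|\Lambda|\log N$. For fixed $R\ge R_0$ we have $\la\cP_{2R/N}\ra\le C_R|\Lambda|/N$.
\end{lemma}

With $j_x=j(\cdot-x)$, we introduce
\[
c_x=a_x/\sqrt N,\qquad A_x=a(j_x)/\sqrt N,\qquad \lambda=[A_x,A_x^*]=\|j\|_2^2/N=CN^{3\kappa}.
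\]
For a family of operators $O_x$ we put $\tn O^2=\Av_x\la O_x^*O_x\ra$. Lemmas \ref{lm:apri} and \ref{lm:pairs} imply
\begin{equation}\label{eq:tn}
\tn c+\tn A\lesssim1,\qquad \tn{c-A}\lesssim r,\qquad \tn{Ac}^2+\tn{A^2}^2\lesssim\frac{\lambda\la\cP_{2r}\ra}{N|\Lambda|}\lesssim\lambda .
\end{equation}

\subsection{Weyl operators and the Husimi field}

Measuring finitely many plane-wave modes in the basis of coherent states produces complex random variables $Z_p$. Their laws are consistent, and they define the {\it Husimi field} $Z=(Z_p)$ of $\Gamma$. For $f\in L^2(\Lambda)$ the series $\la f,Z\ra=\sum_p\overline{f_p}Z_p$ converges in mean square, and
\begin{equation}\label{eq:hus}
\E\,e^{2i\Re\la f,Z\ra}=e^{-\|f\|_2^2/2}\big\la e^{i(a(f)+a^*(f))}\big\ra .
\end{equation}
We use two standard facts. First, suppose that $\|f\|_2=1$ and that $a^*(f)a(f)$ takes the value $n$ with probability $p_n$. Then $|\la f,Z\ra|^2$ has the density $\sum_np_ne^{-s}s^n/n!$. Second, the Husimi field of the Gibbs state of $\dG(e(p))$ has independent, centered, complex Gaussian coordinates with variances $(1-e^{-e(p)/T})^{-1}$.

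Let $\zeta=j*Z/\sqrt N$. Define Wick polynomials by $\sum_{k,l}\wick{\bar\zeta^k\zeta^l}_\lambda\,s^kt^l/(k!\,l!)=e^{s\bar\zeta+t\zeta-\lambda st}$, treating $\zeta$ and $\bar\zeta$ as independent variables. Apply (\ref{eq:hus}) with $f=(h+sj_x)/\sqrt N$, use the Weyl relations, and differentiate in $s$ and $\bar s$. For $k,l\le2$ this gives
\begin{equation}\label{eq:symbol}
\la(A_x^*)^kW(h)A_x^l\ra=e^{\|h\|_2^2/2N}\,\E\Big[e^{2i\Re\la h,Z\ra/\sqrt N}\,\wick{(\bar\zeta(x)-i\bar\beta)^k(\zeta(x)-i\beta)^l}_\lambda\Big],
\end{equation}
where $\beta=(j*h)(x)/N$. The same formula holds with any other mode in place of $j_x$.

For random functions on $\Lambda$ we write $\bE=\E\Av_x$ and $\|k\|_{(p)}=(\bE|k|^p)^{1/p}$. From (\ref{eq:tn}) and (\ref{eq:symbol}),
\begin{equation}\label{eq:z4}
\bE|\zeta|^4=\tn{A^2}^2+4\lambda\tn A^2+2\lambda^2\lesssim\lambda^2 .
\end{equation}

\section{Construction of the condensate field}\label{s:field}

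Fix $\delta\in(0,1)$. Constants may depend on $\delta$. Put
\[
e(p)=1+p^2-(1-\delta)p^2q(p)^2\ge\delta(1+p^2),\qquad \sigma_p=(1-e^{-e(p)/T})^{-1}.
\]
Then $T/\sigma_p\gtrsim\min(1+p^2,T)$, and $T/\sigma_p\to1+p^2$ uniformly on bounded sets.

\begin{proposition}\label{prop:coupling}
On a suitable probability space, $Z=Z^0+\sqrt NY$, where the $Z_p^0$ are independent, centered, complex Gaussians with variances $\sigma_p$, and
\begin{equation}\label{eq:IN}
I_N:=\frac1{|\Lambda|}\,\E\sum_p\frac T{\sigma_p}|Y_p|^2\le F_N(\Gamma)-(1-\delta)\frac{\la\cK_\hi+\cV\ra}{N|\Lambda|}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $b=(1-\delta)p^2q^2$. By (\ref{eq:split}), the right side of (\ref{eq:IN}) bounds $TS(\Gamma|\cG_b)/(N|\Lambda|)$. For a finite set of modes, let $\nu$ and $\nu^0$ be the laws of the Husimi fields of $\Gamma$ and $\cG_b$. Relative entropy decreases under measurements, so $S(\nu|\nu^0)\le S(\Gamma|\cG_b)$.

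Talagrand's inequality \cite{T} states that the squared quadratic Wasserstein distance from a standard real Gaussian measure is at most twice the relative entropy, in every dimension. After rescaling the coordinates, it provides a coupling of $\nu$ and $\nu^0$ with
\[
\E\sum_p|Z_p-Z_p^0|^2/\sigma_p\le S(\nu|\nu^0).
\]
Extend it to a coupling of the full fields, let the set of modes increase, and take a weak limit. Fatou's lemma gives (\ref{eq:IN}).
\end{proof}

We now write
\[
\zeta=g+u_N,\qquad g=j*Z^0/\sqrt N,\qquad u_N=j*Y,
\]
and we call $u_N$ the {\it condensate field}. The fields $g$ and $u_N$ need not be independent. The Gaussian field $g$ is translation invariant, and
\[
\E|g(x)|^2=\lambda+\varrho_N,\qquad \varrho_N=\frac1{N|\Lambda|}\sum_p\frac{\hat j(p)^2}{e^{e(p)/T}-1}\longrightarrow\rho_c .
\]
The limit follows by viewing the sum as a Riemann sum in $p/\sqrt T$. The covariance $C_g(x)=\E\,g(x)\bar g(0)$ satisfies
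\begin{equation}\label{eq:cov}
\int_\Lambda|C_g|^2=\frac1{N^2|\Lambda|}\sum_p\hat j(p)^4\sigma_p^2\lesssim\frac{r^{-3}+T^2}{N^2}\lesssim N^{-2/3}.
\end{equation}
From (\ref{eq:IN}) and (\ref{eq:z4}) we obtain, for every $p<\infty$,
\begin{equation}\label{eq:uN}
\|u_N\|_{(2)}\lesssim1,\qquad \|u_N-u_N(\cdot+y)\|_{(2)}\lesssim|y|+N^{-1/6},\qquad \|u_N\|_{(4)}+\|g\|_{(p)}\lesssim\lambda^{1/2}.
\end{equation}

Call a measurable family $(k_z)_{z\in\Lambda}$ of functions on $\Lambda$ {\it admissible} if $\|k_z\|_{W^{1,\infty}}\le C$ and $k_z$ is supported within distance $C$ of $z$. For such a family $\Av_z|k_z(x)|\lesssim|\Lambda|^{-1}$. This converts averages over $z$ of local integrals into spatial averages, and we use it without further mention. Since $\sigma_p\lesssim T$ and $\|Y-u_N\|_{(2)}^2\lesssim1/T$, we have
\begin{equation}\label{eq:lin}
\Av_z\E\big|\la k_z,Z\ra/\sqrt N-\la k_z,u_N\ra\big|^2\lesssim T/N+1/T\lesssim N^{-1/3}.
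\end{equation}
The next lemma shows that the thermal fluctuations average out, regardless of how they are correlated with $u_N$.

\begin{lemma}\label{lm:lln}
Let $\Theta=\wick{\bar g^kg^l}_{\lambda+\varrho_N}$ with $1\le k+l\le4$. Let $P$ be a monomial in $u_N,\bar u_N$ of degree $d\le4-k-l$. Then $\Av_z\E|\int k_zP\Theta\,dx|\to0$ for every admissible family.
\end{lemma}

\begin{proof}
Let $s=N^{-1/9}$, and let $\eta_s$ be the normalized indicator function of $B(0,s)$. The covariance of $\Theta$ is bounded by $C|C_g|^{k+l}\lesssim\lambda^3|C_g|$. By (\ref{eq:cov}) and the equivalence of moments of Gaussian polynomials,
\[
\|\eta_s*\Theta\|_{(4)}^2\lesssim\|\eta_s*\Theta\|_{(2)}^2\lesssim\lambda^3(s^{-3}N^{-2/3})^{1/2}=\lambda^3N^{-1/6}.
\]
Interpolation in (\ref{eq:uN}) gives $\|u_N-u_N(\cdot+y)\|_{(3)}\lesssim\lambda^{1/3}N^{-1/27}$ for $|y|\le s$. Now write
\[
\int k_zP\Theta=\int k_zP\,(\eta_s*\Theta)+\int\big(k_zP-\eta_s*(k_zP)\big)\Theta .
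\]
For the first term use H\"older's inequality with all factors in $L^4$. In the second, put the increment of $u_N$ in $L^3$, the other $d-1\le2$ factors in $L^4$, and $\Theta$ in $L^6$. The increment of $k_z$ is $O(s)$. The total is $\lesssim\lambda^3N^{-1/27}=o(1)$.
\end{proof}

\begin{proposition}\label{prop:rep}
Let $h\in C_c^\infty(\bR^3)$, let $e_z=e^{2i\Re\la h_z,u_N\ra}$, and let $(k_z)$ be admissible. Write $\approx$ if the average over $z$ of the modulus of the difference tends to zero. Then
\begin{gather}
\la W(h_z)\ra\approx\E\,e_z,\qquad N^{-1/2}\la W(h_z)a(k_z)\ra\approx\E\,e_z\la k_z,u_N\ra,\label{eq:rep1}\\
N^{-1}\la\dG(k_z)\ra\approx\E\int k_z\,(|u_N|^2+\rho_c),\label{eq:rep2}\\
\int\overline{h_z(x)}\,\la A_x^*W(h_z)A_x^2\ra\,dx\approx\E\,e_z\big\la h_z,(|u_N|^2+2\rho_c)u_N\big\ra .\label{eq:rep3}
\end{gather}
Moreover,
\begin{equation}\label{eq:rep4}
\tn{A^2}^2=\bE\big[|u_N|^4+4\rho_c|u_N|^2+2\rho_c^2\big]+o(1).
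\end{equation}
\end{proposition}

\begin{proof}
The relations (\ref{eq:rep1}) follow from (\ref{eq:symbol}) and (\ref{eq:lin}). In (\ref{eq:rep2}) we may replace $c_x^*c_x$ by $A_x^*A_x$, by (\ref{eq:tn}). We then apply (\ref{eq:symbol}) to all remaining expressions. The terms containing $\beta$, and the prefactor, produce errors $O(\lambda^2/N)$. By (\ref{eq:lin}), the phase differs from $e_z$ by $O(N^{-1/12})$ in $L^4$. It multiplies a cubic polynomial of size $\lambda^{3/2}$ in $L^{4/3}$, so it may be replaced by $e_z$. With $\lambda'=\lambda+\varrho_N$, we have
\begin{gather*}
\wick{|\zeta|^2}_\lambda=\wick{|\zeta|^2}_{\lambda'}+\varrho_N,\qquad \wick{|\zeta|^2\zeta}_\lambda=\wick{|\zeta|^2\zeta}_{\lambda'}+2\varrho_N\zeta,\\
\wick{|\zeta|^4}_\lambda=\wick{|\zeta|^4}_{\lambda'}+4\varrho_N\wick{|\zeta|^2}_{\lambda'}+2\varrho_N^2 .
\end{gather*}
Insert $\zeta=g+u_N$ and expand binomially into ordinary powers of $u_N$ and Wick powers of $g$. Every term containing $g$ is negligible by Lemma \ref{lm:lln}.
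\end{proof}

It remains to relate these expressions to the dynamics. Fix $R\ge4R_0$. Let $\mu$ be a real radial function with
\begin{equation}\label{eq:mu}
\operatorname{supp}\mu\subset\{R/(2N)\le|x|\le R/N\},\qquad \int\mu=1,\qquad |\mu|\le C(N/R)^3,
\end{equation}
where $C$ does not depend on $R$. The operator
\[
D_y=c_y\,a(\mu(\cdot-y))/\sqrt N
\]
annihilates two particles just outside the range of their interaction. By Lemma \ref{lm:pairs},
\begin{equation}\label{eq:D}
\tn D^2\le N^{-2}\|\mu\|_2^2\,\la\cP_{R/N}\ra/|\Lambda|\le C_R .
\end{equation}
We define
\[
\cD_t(h)=N^{-1/2}a\big((-\Delta+\Phi_{N,t})h\big)+8\pi a_0\int\overline{h(y)}\,c_y^*D_y\,dy .
\]
The following theorem is the dynamical core of the paper. It is proved in Section \ref{s:key}.

\begin{thm}\label{thm:key}
In the setting of Theorem \ref{thm:main}, for every $R\ge4R_0$ there is a $\mu$ as in (\ref{eq:mu}) with the following property. Let $J_s(h)=\tr\Gamma_{N,s}W(h)\cD_s(h)$. For $h\in C_c^\infty(\bR^3)$ and $t$ in a bounded interval, $\Av_z|J_t(h_z)|\le C$ and
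\[
\Av_z\Big|\tr\Gamma_{N,t}W(h_z)-\tr\Gamma_NW(h_z)-\int_0^t\big(J_s(h_z)+\overline{J_s(-h_z)}\big)ds\Big|\le CN^{-1/5}.
\]
The constant may depend on $R$, $h$ and the interval, but not on $L$ or $N$.
\end{thm}

\section{The nonlinear terms}\label{s:nonlin}

In this section we replace $D_y$, which lives on the scale $1/N$, by $A_y^2$. This is possible when the other particles do not crowd around $y$. Let
\[
\omega(x)=\min\Big(1,\frac{2R}{N|x|}\Big){\bf 1}(|x|\le2r),\qquad \cN_y=\dG(\omega(\cdot-y)),\qquad \Pi_y={\bf 1}(\cN_y<1).
\]
Then $1-\Pi_y\le\cN_y$. Splitting the pairs at the distance $N^{-2/3}$ and using Lemma \ref{lm:pairs}, we get
\begin{equation}\label{eq:bad}
\Av_y\la c_y^*\cN_yc_y\ra\le\frac{\la\cP_{N^{-2/3}}+2RN^{-1/3}\cP_{2r}\ra}{N|\Lambda|}\le C_RN^{-1/3}.
\end{equation}

\begin{lemma}\label{lm:contact}
We have $\tn{\Pi(D-Ac)}\le CR^{-1/2}+o(1)$, with $C$ independent of $R$. If $\mu\ge0$, then also
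\begin{equation}\label{eq:dyson}
4\pi a_0\tn{\Pi D}^2\le\frac{\la\cK_\hi+\cV\ra}{N|\Lambda|}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Call $y\in X$ {\it good} if $\sum_{y'\in X\setminus\{y\}}\omega(y'-y)<1$. A good point has no other point within distance $2R/N$. A ball of radius $r$ contains at most $1+Nr/R$ good points. By permutation symmetry,
\begin{equation}\label{eq:good}
N^2|\Lambda|\,\tn{\Pi(D-Ac)}^2=\int dX\sum_{y\ \rm good}\big|(\mu*\psi_X-\psi_X^\lo)(y)\big|^2 .
\end{equation}
With $\eta_r$ the normalized indicator function of $B(0,r)$, write
\[
\mu*\psi_X-\psi_X^\lo=(\mu-\eta_r)*\psi_X^\hi+\eta_r*\psi_X^\hi+(\mu*\psi_X^\lo-\psi_X^\lo).
\]
By Newton's theorem, $\mu-\eta_r=\operatorname{div}E$ for a field $E$ supported in $B(0,r)$, with $|E(x)|\lesssim\min(|x|^{-2},N^2/R^2)$. Hence
\[
\int|E(y-x)|\,|E(y'-x)|\,dx\lesssim\frac NR\,\omega(y-y').
\]
By Schur's test, the Gram matrix of the fields $E(y-\cdot)$, with $y$ good, has norm $\lesssim N/R$. The first term therefore contributes at most $C(N/R)\la\cK_\hi\ra$ to (\ref{eq:good}). By the bound on the number of good points in a ball, the second contributes at most $C(N/R)r^{-2}\la\cN_\hi\ra$. By (\ref{eq:lo}), the third contributes at most $C(R/N)^2r^{-5}\la\cP_{3r}\ra=o(N^2|\Lambda|)$. Lemma \ref{lm:apri} now gives the first claim.

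For $\mu\ge0$, Dyson's lemma \cite[Lemma 2.5]{LSSY} and Jensen's inequality state that
\[
\int_{B(y,R/N)}\Big(|\nabla\phi|^2+\frac12V_N(x-y)|\phi|^2\Big)dx\ge\frac{4\pi a_0}N\int\mu(x-y)|\phi|^2dx\ge\frac{4\pi a_0}N|\mu*\phi(y)|^2 .
\]
We apply this to $\phi=\psi_X$ and sum over the good points, whose balls are disjoint. We then use $|\nabla\psi_X|^2\le(1+\varepsilon)|\nabla\psi_X^\hi|^2+(1+\varepsilon^{-1})|\nabla\psi_X^\lo|^2$. By (\ref{eq:lo}), the last term contributes at most $C_\varepsilon(R/N)^3r^{-5}\la\cP_{3r}\ra=o(N|\Lambda|)$. Since $\varepsilon$ is arbitrary, (\ref{eq:dyson}) follows from (\ref{eq:first}).
\end{proof}

\begin{proposition}\label{prop:cubic}
For $h\in C_c^\infty(\bR^3)$, and with $C$ independent of $R$,
\[
\Av_z\int|h_z(y)|\,\big|\la c_y^*W(h_z)D_y\ra-\la A_y^*W(h_z)A_y^2\ra\big|\,dy\le CR^{-1/2}+o(1).
\]
\end{proposition}

\begin{proof}
Write $W=W(h_z)$ and omit the index $y$. Then
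\[
c^*WD-A^*WA^2=c^*W\Pi(D-Ac)+c^*W(1-\Pi)(D-Ac)+(c-A)^*WAc+A^*WA(c-A).
\]
We apply the Cauchy-Schwarz inequality to each term. The first is bounded by Lemma \ref{lm:contact}. Conjugation by $W$ shifts $a_x$ by $ih_z(x)/\sqrt N$, so
\[
\|(1-\Pi_y)W^*\xi\|\le\|\cN_y^{1/2}\xi\|+CN^{-1/2}\|\xi\| .
\]
By (\ref{eq:bad}), (\ref{eq:tn}) and (\ref{eq:D}), the second term is at most $C_RN^{-1/6}\lambda^{1/2}$. The third is $O(r\lambda^{1/2})$. For the fourth we use $\|A^*W^*A\psi\|\lesssim\|A^2\psi\|+\lambda^{1/2}\|A\psi\|$, which again gives $O(r\lambda^{1/2})$.
\end{proof}

The bound on $\|u_N\|_{(4)}$ in (\ref{eq:uN}) diverges slowly. The next proposition gives a uniform bound with the sharp constant, after a truncation.

\begin{proposition}\label{prop:quartic}
With $M=\lfloor N^{1/10}\rfloor$, we have
\begin{equation}\label{eq:quartic}
4\pi a_0\,\bE\Big[|u_N|^4{\bf 1}\big(|u_N|^2\le\lambda M/8\big)+4\rho_c|u_N|^2+2\rho_c^2\Big]\le\frac{\la\cK_\hi+\cV\ra}{N|\Lambda|}+o(1).
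\end{equation}
In particular, $|u_N|^3$ is uniformly integrable with respect to $\bE$.
\end{proposition}

\begin{proof}
Let $\hat e=j_y/\|j\|_2$ and $n_y=a^*(\hat e)a(\hat e)$. Define $S_y={\bf 1}(n_y\le M)A_y^2$. This operator acts only on the mode $\hat e$, and $\|S_y\|\lesssim\lambda M$. We decompose
\[
A^2=A(A-c)+(1-\Pi)Ac+\Pi(Ac-D)+\Pi D
\]
and pair this with $S$. Since $S^*A^2=S^*S$, (\ref{eq:tn}) and Lemma \ref{lm:contact} give
\begin{equation}\label{eq:dual}
\tn S^2\le C(\lambda M)^{3/2}r+C\lambda^{1/2}\tn{(1-\Pi)S}+\tn S\big(CR^{-1/2}+o(1)+\tn{\Pi D}\big).
\end{equation}
The first term is $o(1)$. To bound the second, note that $a_x-\hat e(x)a(\hat e)$ commutes with $S_y$. Therefore
\[
\|a_xS_y\psi\|\lesssim\lambda M\Big(\|a_x\psi\|+|\hat e(x)|\big(M^{1/2}\|\psi\|+\|a(\hat e)\psi\|\big)\Big).
\]
We square, integrate against $\omega(x-y)$, and average over $y$. Using $\int\omega\lesssim Rr^2/N$ and $|\hat e|^2\lesssim r^{-3}$, we find
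\[
\tn{(1-\Pi)S}^2\lesssim R\lambda^2M^3\big(r^2+(Nr)^{-1}\big)\le C_RN^{-1/3}.
\]
Choose $\mu\ge0$. Then (\ref{eq:dual}) and (\ref{eq:dyson}) show that $\tn S$ is bounded. Since $R$ is arbitrary, they also give
\begin{equation}\label{eq:S}
4\pi a_0\tn S^2\le\la\cK_\hi+\cV\ra/(N|\Lambda|)+o(1).
\end{equation}

We now compare $S$ with $A^2$. If $s$ has the density $e^{-s}s^n/n!$ with $n>M$, Chebyshev's inequality gives $\E[s^2{\bf 1}(s>M/2)]\ge(1-4/M)(n+1)(n+2)$. By the first fact after (\ref{eq:hus}), and by (\ref{eq:z4}),
\[
\tn{A^2}^2-\tn S^2\le\lambda^2\Av_y\la n_y^2{\bf 1}(n_y>M)\ra\le\bE\big[|\zeta|^4{\bf 1}(|\zeta|^2>\lambda M/2)\big]+C\lambda^2/M .
\]
The event $|\zeta|^2>\lambda M/2$ has probability $\lesssim1/M$. By H\"older's inequality, replacing $|\zeta|^4$ by $|u_N|^4$ on this event costs $O(\lambda^2M^{-1/8})=o(1)$. On the part of the event where $|u_N|^2\le\lambda M/8$, we have $|g|^2\ge\lambda M/8$, which has probability at most $e^{-cM}$. Thus
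\[
\tn{A^2}^2-\tn S^2\le\bE\big[|u_N|^4{\bf 1}(|u_N|^2>\lambda M/8)\big]+o(1).
\]
Together with (\ref{eq:rep4}) and (\ref{eq:S}), this proves (\ref{eq:quartic}). Uniform integrability follows, because $\bE[|u_N|^3{\bf 1}(|u_N|^2>\lambda M/8)]\lesssim\lambda^2M^{-1/2}\to0$.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The entropy and the number of particles are conserved. The energy balance therefore reads
\begin{equation}\label{eq:bal}
F_N(\Gamma_{N,t})+\frac{\tr\Gamma_{N,t}\dG(\Phi_{N,t})}{N|\Lambda|}=F_N(\Gamma_N)+\frac{\tr\Gamma_N\dG(\Phi_{N,0})}{N|\Lambda|}+\int_0^t\frac{\tr\Gamma_{N,s}\dG(\dot\Phi_{N,s})}{N|\Lambda|}\,ds .
\end{equation}
By Lemma \ref{lm:apri} at time zero, $F_N(\Gamma_{N,t})\le C(1+t)$. Sections \ref{s:fock}--\ref{s:nonlin} thus apply to $\Gamma_{N,t}$ for every $t$. Let $u_{N,t}$ be the corresponding condensate field.

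\medskip

{\it Compactness.} By Theorem \ref{thm:key}, the expression on the left of (\ref{eq:conv}) is, up to $o(1)$, Lipschitz in $t$ on bounded intervals, uniformly in $N$. By the bound on $\la\cN\ra$, it is also uniformly continuous in $h\in L^2$, for $h$ supported in a fixed ball. A diagonal argument yields a subsequence along which it converges for all $t$, $h$ and $\chi$. We may assume that $F_N(\Gamma_N)$ and $\tr\cN\Gamma_N/(N|\Lambda|)$ converge as well.

For $z$ uniform in $\Lambda$, consider the random pair
\begin{equation}\label{eq:pair}
\big(\Phi_N(\cdot,\cdot+z),\,u_{N,t}(\cdot+z)\big)\in\cA\times L^2_{\rm loc}(\bR^3).
\end{equation}
Its laws are tight, by (\ref{eq:uN}) and the Kolmogorov-Riesz criterion. By (\ref{eq:rep1}), they converge to a translation invariant measure $\nu_t$, which is characterized by (\ref{eq:conv}). In particular, $\nu_t$ depends neither on $\delta$ nor on the choice of the coupling. By Proposition \ref{prop:quartic}, expectations of local integrals of polynomials of degree at most three in $u_{N,t}$ converge too, also after multiplication by a bounded continuous functional.

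\medskip

{\it Mass and energy.} Let $(\Phi,u)$ have law $\nu_t$. The identity for the mass follows from (\ref{eq:rep2}). Let $\vartheta_s=s^{-3}\vartheta(\cdot/s)$ with $s>0$ fixed. Then $(1+p^2)\hat\vartheta(sp)^2\le(1+o(1))T/\sigma_p$, uniformly in $p$. Letting $N\to\infty$ and then $s\to0$, we get
\[
\bE\big[|\nabla u|^2+|u|^2\big]\le\liminf_NI_N .
\]
We combine this with (\ref{eq:IN}), (\ref{eq:quartic}) and Fatou's lemma, and then let $\delta\to0$. The result is
\begin{equation}\label{eq:liminf}
\cE(u)\le\liminf_NF_N(\Gamma_{N,t}).
\end{equation}
The terms of (\ref{eq:bal}) containing $\Phi_N$ converge, by (\ref{eq:rep2}) with $k_z=h_z\Phi_{N,t}$ or $k_z=h_z\dot\Phi_{N,s}$, where $\int h=1$. The contributions of $\rho_c$ cancel. This proves the statements of part (ii) for the measures $\nu_t$.

\medskip

{\it The equation of motion.} Let $G_t(\Phi,u)$ be the right side of (\ref{eq:GP}). By Proposition \ref{prop:cubic}, (\ref{eq:rep1}) and (\ref{eq:rep3}), for every $s$,
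\[
\limsup_N\Big|\Av_z\chi\big(\Phi_N(\cdot,\cdot+z)\big)J_s(h_z)-\int\chi(\Phi)e^{2i\Re\la h,u\ra}\la h,G_s\ra\,d\nu_s\Big|\le CR^{-1/2}.
\]
We insert this in Theorem \ref{thm:key}, use Fatou's lemma in $s$, and let $R\to\infty$. With $\Xi=\chi(\Phi)e^{2i\Re\la h,u\ra}$, we obtain Hopf's equation
\begin{equation}\label{eq:hopf}
\int\Xi\,d\nu_t-\int\Xi\,d\nu_0=\int_0^t\int2i\Re\la h,-iG_s\ra\,\Xi\,d\nu_s\,ds .
\end{equation}
By (\ref{eq:liminf}) and Lemma \ref{lm:super}, the $\nu_t$ are the laws of $(\Phi,u_t)$ for a homogeneous statistical solution. This proves parts (i) and (ii). Part (iii) follows from Lemma \ref{lm:ws}.
\end{proof}

\section{Key bounds on the dressed Weyl operators}\label{s:key}

In this section we prove Theorem \ref{thm:key}. We fix $z$ and write $h$ for $h_z$. Constants may depend on $R$ and $h$.

\subsection{The dressed field}

The scattering solution $f_0$ is radial, non-decreasing and takes values in $[0,1)$. It is also Lipschitz. Without a hard core, $f_0'(s)=(8\pi s^2)^{-1}\int_{B(0,s)}Vf_0\lesssim\|V\|_3$. With a hard core, $f_0$ vanishes in the core, and $f_0'(s)\le a_0/s^2$ outside.

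Let $0\le\chi_0\le1$ be smooth and radial, equal to one on $B(0,1/2)$ and supported in $B(0,1)$. Put
\[
w(x)=(1-f_0(Nx))\,\chi_0(Nx/R)^2,\qquad f=1-w .
\]
Then $|\nabla f|^2\lesssim N^2w$, because $1-f_0\ge a_0/R$ on $B(0,R)$. Outside the core,
\begin{equation}\label{eq:U}
(-2\Delta+V_N)f=U,\qquad U=2\,\Delta w\,{\bf 1}(|x|\ge R/(2N)).
\end{equation}
By the divergence theorem, $\int U=8\pi a_0/N$. The function $\mu=NU/(8\pi a_0)$ satisfies (\ref{eq:mu}).

With $F(x;X)=\prod_{y\in X}f(x-y)$, we define the dressed annihilation operator and two generators:
\[
(b\psi)(X)=\int\overline{h(x)}F(x;X)\psi_X(x)\,dx,\qquad B=\frac{i(b+b^*)}{\sqrt N},\qquad B_0=\frac{i(a(h)+a^*(h))}{\sqrt N}.
\]
Thus $W(h)=e^{B_0}$. Both $b$ and $b^*$ respect the hard core. If $b^\sharp$ is either of them and $\xi$ has $n$ particles, then $\|b^\sharp\xi\|\lesssim(n+1)^{1/2}\|\xi\|$. By Leibniz' rule,
\[
\|(\cK+\cV)^{1/2}b^\sharp\xi\|\le C(n+1)^{1/2}\|(\cK+\cV)^{1/2}\xi\|+C_N(n+1)^2\|\xi\| .
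\]
Hence $e^{sB}$ is unitary. On an $n$-particle vector in the form domain, its power series converges in the form norm, even after multiplication by any power of $\cN$. This justifies the differentiations below.

Let $Q'\subset Q$ be the neighborhoods of $\operatorname{supp}h$ of widths $1/2$ and $1$. Let $\cN_Q$ and $\cP_Q$ count the particles in $Q$ and the ordered pairs in $Q$ at distance at most $2R/N$. Let $\cH_Q$ be the form $\int_Q\|\nabla_xa_x\psi\|^2dx$ plus the interaction energy of the pairs in $Q$. Our errors are measured by
\[
\fn=1+\cN_Q/N,\qquad \fq=\fn+N\cP_Q,\qquad \fe=\fq+\cH_Q/N .
\]
Covering $Q$ by $O(r^{-3})$ sets of diameter $r$ gives $\Av_z\la\cN_Q^2\ra\lesssim r^{-3}\la\cP_r+\cN\ra/|\Lambda|$. By (\ref{eq:bal}) and Lemmas \ref{lm:apri} and \ref{lm:pairs}, in the state $\Gamma_{N,t}$ and for bounded $t$,
\begin{equation}\label{eq:loc}
\Av_z\la\fq\ra\lesssim1,\qquad \Av_z\la\fn^2\ra\lesssim N^{3\kappa},\qquad \Av_z\la\fe\ra\lesssim N^{2/3}.
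\end{equation}

Let $m=m(x;X)$ be the number of points of $X$ within distance $2R/N$ of $x$. Then
\begin{equation}\label{eq:m0}
\int_{Q'}m\,dx\lesssim N^{-2}\fn(X),\qquad \int dX\int_{Q'}m|\psi_X|^2dx\le N^{-1}\|\fq^{1/2}\psi\|^2 .
\end{equation}
Consequently,
\begin{equation}\label{eq:m}
\int dX\int_{Q'}m\,|\xi(X)|\,|\psi_X(x)|\,dx\lesssim N^{-3/2}\|\fn^{1/2}\xi\|\,\|\fq^{1/2}\psi\| .
\end{equation}
Powers of $\fn$ can be moved from $\psi$ to $\xi$, since $\fn(X)\le\fn(x,X)\le2\fn(X)$. In particular,
\begin{equation}\label{eq:cD}
|\la\xi,\cD_t(h)\psi\ra|\lesssim\|\fn^{1/2+k}\xi\|\,\|\fn^{-k}\fq^{1/2}\psi\|\qquad(k=0,1/2).
\end{equation}

\subsection{The commutator with the Hamiltonian}

\begin{lemma}\label{lm:comm}
Let $\fh$ be the form of $\cH_N(t)$, and let $\cC(\xi,\psi)=N^{-1/2}\big(\fh(b^*\xi,\psi)-\fh(\xi,b\psi)\big)$. Then
\[
|\cC(\xi,\psi)-\la\xi,\cD_t(h)\psi\ra|\lesssim N^{-1}\|\fe^{1/2}\xi\|\,\|\fe^{1/2}\psi\| .
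\]
The same holds for the form $\cH_Q$, with $\Phi_N$ set to zero.
\end{lemma}

\begin{proof}
For $X=(y_k)$, let $f_k,w_k,V_k,U_k$ denote $f,w,V_N,U$ evaluated at $x-y_k$, and let $\nabla_k=\nabla_{y_k}$. Let $F_k$ and $F_{kl}$ be the product $F$ with the indicated factors omitted. All integrals are over $x$ and $X$. The terms containing $\nabla_k\bar\xi\cdot\nabla_k\psi_X$, or the interaction within $X$, cancel. Since $\nabla_kF=-F_k\nabla f_k$, we are left with
\begin{align*}
\sqrt N\,\cC={}&\int F\bar\xi\,\big(\nabla\bar h\cdot\nabla_x\psi_X+\Phi_{N,t}\bar h\psi_X\big)\\
&+\sum_k\int\bar hF_k\Big(\bar\xi\,\nabla f_k\cdot(\nabla_x-\nabla_k)\psi_X+V_kf_k\bar\xi\psi_X+\psi_X\nabla f_k\cdot\nabla_k\bar\xi\Big).
\end{align*}
Only particles in $Q$ enter this expression, so $\cH_Q$ gives the same result without $\Phi_N$.

The function $G=\bar hF_k\bar\xi\psi_X$ belongs to $W^{1,1}$, it vanishes when $x-y_k$ is in the core, and $V_kf_kG$ is integrable. Since $f$ is Lipschitz, we can test (\ref{eq:U}) with $G$ in the variable $x-y_k$, after truncating and mollifying $G$. This gives
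\[
\int\big(\nabla f_k\cdot(\nabla_x-\nabla_k)G+V_kf_kG\big)=\int U_kG .
\]
We insert this identity, and we integrate by parts in the first line. The result is
\begin{equation}\label{eq:ident}
\begin{split}
\sqrt N\,\cC={}&\int\Big[F(-\Delta+\Phi_{N,t})\bar h-2\nabla\bar h\cdot\nabla_xF+\bar h\sum_kU_kF_k-\bar h\sum_{k\ne l}F_{kl}\nabla f_k\cdot\nabla f_l\Big]\bar\xi\psi_X\\
&+2\int\bar h\,\psi_X\sum_kF_k\nabla f_k\cdot\nabla_k\bar\xi .
\end{split}
\end{equation}
On the other hand,
\[
\sqrt N\la\xi,\cD_t(h)\psi\ra=\int\Big[(-\Delta+\Phi_{N,t})\bar h(x)+\sum_k\bar h(y_k)U_k\Big]\bar\xi\psi_X .
\]
There are three kinds of errors.

The two-body errors involve $1-F$, $\nabla_xF$ and $\sum_k(\bar h(x)-\bar h(y_k))U_k$. These are all $O(Nm)$, so (\ref{eq:m}) gives the required bound.

For the three-body errors, let $m'\le m$ count the points within distance $R/N$ of $x$. The sums $\sum_kU_k(F_k-1)$ and $\sum_{k\ne l}F_{kl}\nabla f_k\cdot\nabla f_l$ vanish unless $m'\ge2$. The first is $O(N^2m')$. So is the second, because the product $F_{kl}$ screens large clusters:
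\[
\sum_{k\ne l}F_{kl}|\nabla f_k||\nabla f_l|\lesssim e^{-\sum_kw_k}\,m'\sum_k|\nabla f_k|^2\lesssim N^2m'\,e^{-\sum_kw_k}\sum_kw_k\lesssim N^2m' .
\]
We have $\int_{Q'}m'{\bf 1}(m'\ge2)\,dx\lesssim N^{-3}\cP_Q\le N^{-4}\fq$. By (\ref{eq:m0}), these terms contribute to $\cC$ at most
\[
CN^{-1/2}\,N^2\,N^{-2}\|\fq^{1/2}\xi\|\;N^{-1/2}\|\fq^{1/2}\psi\|=CN^{-1}\|\fq^{1/2}\xi\|\,\|\fq^{1/2}\psi\| .
\]

Finally, the sum in the last line of (\ref{eq:ident}) is at most $CNm^{1/2}\big(\sum_{|y_k-x|\le R/N}|\nabla_k\xi|^2\big)^{1/2}$. Its contribution to $\cC$ is at most
\[
CN^{1/2}\,N^{-3/2}\|\cH_Q^{1/2}\xi\|\;N^{-1/2}\|\fq^{1/2}\psi\|\lesssim N^{-1}\|\fe^{1/2}\xi\|\,\|\fq^{1/2}\psi\| .\qedhere
\]
\end{proof}

\subsection{Comparison of $e^{B}$ with the Weyl operator}

\begin{lemma}\label{lm:flow}
Let $|s|\le1$. For $\Omega\in\{\fn^2,\fq,\fn^{-2}\fq\}$ we have
\begin{equation}\label{eq:gron}
\|\Omega^{1/2}e^{sB}\psi\|+\|\Omega^{1/2}e^{sB_0}\psi\|\lesssim\|\Omega^{1/2}\psi\|,\qquad \|\fe^{1/2}e^{sB}\psi\|\lesssim\|\fe^{1/2}\psi\| .
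\end{equation}
The difference $\Delta_s=(e^{sB}-e^{sB_0})\psi$ satisfies
\begin{equation}\label{eq:diff}
\|\fn^{1/2}\Delta_s\|\lesssim N^{-1/2}\|\fn\psi\|,\qquad \|\fn^{-1/2}\fq^{1/2}\Delta_s\|\lesssim N^{-1/4}\|\fq^{1/2}\psi\| .
\end{equation}
\end{lemma}

\begin{proof}
For a multiplication operator $\Omega$, both $|\la\xi,[\Omega,B]\xi\ra|$ and $|\la\xi,[\Omega,B_0]\xi\ra|$ are at most
\[
2N^{-1/2}\int|h(x)|\,|\Omega(x,X)-\Omega(X)|\,|\xi(X)|\,|\xi_X(x)|\,dx\,dX .
\]
Adding a point $x\in\operatorname{supp}h$ increases $\fn$ by $1/N$, and it increases $\fq$ by $1/N+2Nm$. For $\Omega=\fn^k\fq$ we therefore have
\begin{equation}\label{eq:incr}
|\Omega(x,X)-\Omega(X)|\lesssim\frac{\Omega(X)}{N\fn(X)}+N\fn(X)^km,\qquad \Omega(X)\lesssim\Omega(x,X).
\end{equation}
For $\Omega=\fn^2$ the term with $m$ is absent. By the Cauchy-Schwarz inequality and (\ref{eq:m}), the commutators are $\lesssim\la\xi,\Omega\xi\ra$. For $\xi=e^{sB}\psi$, Lemma \ref{lm:comm} and (\ref{eq:cD}) show that the $s$-derivative of $\|\cH_Q^{1/2}\xi\|^2$ is $O(\|\fe^{1/2}\xi\|^2)$. Gronwall's lemma gives (\ref{eq:gron}).

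The operator $B-B_0$ creates or annihilates a particle in the orbital $h(F-1)/\sqrt N$. By (\ref{eq:m0}), $\int|h|^2(1-F)^2dx\lesssim N^{-2}\fn$. In the symmetrized sum defining the creation part, at most $\cN_Q+1$ terms are non-zero. Hence, by the Cauchy-Schwarz inequality,
\[
\|\Omega^{1/2}(b^*-a^*(h))\xi\|^2\le\int(\cN_Q(X)+1)\,|h|^2(1-F)^2\,\Omega(x,X)\,|\xi(X)|^2dx\,dX .
\]
For the annihilation part we have the pointwise bound $|(b-a(h))\xi(X)|^2\lesssim N^{-2}\fn(X)\int_Q|\xi_X|^2$. Taking $\Omega=1$ and $\Omega=\fn^{-2}\fq$, and using (\ref{eq:incr}) and (\ref{eq:m0}), we get
\[
\|(B-B_0)\xi\|\lesssim N^{-1}\|\fn\xi\|,\qquad \|\fn^{-1}\fq^{1/2}(B-B_0)\xi\|\lesssim N^{-1/2}\|\fq^{1/2}\xi\| .
\]
Since $\Delta_s=\int_0^se^{(s-\tau)B_0}(B-B_0)e^{\tau B}\psi\,d\tau$, (\ref{eq:gron}) gives
\[
\|\Delta_s\|\lesssim N^{-1}\|\fn\psi\|,\qquad \|\fn^{-1}\fq^{1/2}\Delta_s\|\lesssim N^{-1/2}\|\fq^{1/2}\psi\| .
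\]
By (\ref{eq:gron}) we also have $\|\fn\Delta_s\|\lesssim\|\fn\psi\|$ and $\|\fq^{1/2}\Delta_s\|\lesssim\|\fq^{1/2}\psi\|$. Interpolation proves (\ref{eq:diff}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

The state $\Gamma_N$ is a mixture of vectors of finite energy, each with a fixed number of particles. Let $\psi=\psi_t$ be the evolution of one of them, and put $\xi_s=e^{sB}\psi$. Differentiating $\fh(\xi_{s-1},\xi_s)$ in $s$, we find
\begin{equation}\label{eq:ddt}
\frac d{dt}\la\psi,e^B\psi\ra=i\big(\fh(\xi_0,\xi_1)-\fh(\xi_{-1},\xi_0)\big)=\int_0^1\Big(\cC(\xi_{s-1},\xi_s)-\overline{\cC(\xi_s,\xi_{s-1})}\Big)ds .
\end{equation}
By Lemma \ref{lm:comm} and (\ref{eq:gron}), replacing $\cC$ by the form of $\cD_t(h)$ costs $O(N^{-1}\la\fe\ra)$. Next we replace $B$ by $B_0$ in both vectors. We use (\ref{eq:cD}) with $k=0$ for the vector on the left, and with $k=1/2$ for the vector on the right. By (\ref{eq:diff}), the cost is $O(N^{-1/4}\la\fn^2+\fq\ra)$.

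The first term in (\ref{eq:ddt}) has now become $\la\psi,W(h)e^{-sB_0}\cD_t(h)e^{sB_0}\psi\ra$. Conjugation by $e^{sB_0}$ shifts each of the operators $c_y$ and $a(\mu(\cdot-y))/\sqrt N$ by a number of size $O(1/N)$. So does commuting $c_y^*$ through $W(h)$. Since
\[
\int_{\operatorname{supp}h}\big(\|c_y\psi\|^2+N^{-1}\|a(\mu(\cdot-y))\psi\|^2+\|D_y\psi\|^2\big)dy\lesssim\la\fq\ra,
\]
this term equals $\la\psi,W(h)\cD_t(h)\psi\ra+O(N^{-1}\la\fq\ra)$. For the same reason, the order of $W(h)$ and $c_y^*$ in $J_t(h)$ is immaterial, as was used in Section \ref{s:main}. The second term is treated in the same way, using $\cD_t(-h)=-\cD_t(h)$. Summing over the mixture, we obtain
\[
\Big|\frac d{dt}\tr\Gamma_{N,t}e^B-J_t(h)-\overline{J_t(-h)}\Big|\lesssim N^{-1}\la\fe\ra+N^{-1/4}\la\fn^2+\fq\ra .
\]
Moreover, $|\tr\Gamma_{N,t}(e^B-W(h))|\lesssim N^{-1/2}\la\fn^2\ra$ by (\ref{eq:diff}), and $|J_t(h)|\lesssim\la\fq\ra$ by (\ref{eq:cD}) and (\ref{eq:gron}). We integrate in time and average over $z$. By (\ref{eq:loc}), the total error is $\lesssim N^{-1/3}+N^{-1/4+3\kappa}\lesssim N^{-1/5}$. \qed

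\appendix

\section{Properties of statistical solutions}\label{s:stat}

\begin{lemma}\label{lm:super}
Let $\nu_t$ be translation invariant probability measures on $\cA\times L^2_{\rm loc}(\bR^3)$ which satisfy (\ref{eq:hopf}), and for which $\cE$ is locally bounded in $t$. Then there is a homogeneous statistical solution such that $(\Phi,u_t)$ has law $\nu_t$ for every $t$.
\end{lemma}

\begin{proof}
We use the superposition principle of \cite[Theorem 7.1]{AT}. It concerns a weakly continuous curve of probability measures on $\bR^{\mathbb N}$ which solves the continuity equation against smooth cylinder functions, for a Borel vector field whose components are integrable along the curve. It states that such a curve consists of the time marginals of a probability measure on integral curves of the field.

Choose a countable set of functions $h_k\in C_c^\infty(\bR^3)$ which separates distributions and is invariant under rational translations and under multiplication by $i$. As coordinates we take the numbers $\Re\la h_k,u\ra$ and the values of $\Phi$ at rational points. They define a continuous injection of the Polish space $\cA\times L^2_{\rm loc}$ into $\bR^{\mathbb N}$, and hence a Borel isomorphism onto a Borel set. The vector field has the components $\Re\la h_k,-iG_t\ra$ and zero, respectively. We set it to zero off the image of $\cA\times L^4_{\rm loc}$. Its components belong to $L^{4/3}(d\nu_t\,dt)$, locally in time.

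By Fourier inversion, (\ref{eq:hopf}) is the continuity equation for this field, and it implies weak continuity. Applying the superposition principle on unit intervals and gluing, we obtain a measure on integral curves on $[0,\infty)$ with marginals $\nu_t$.

The set of all such measures is convex. It is tight, by the $L^{4/3}$ bound. It is closed, because the marginals are fixed and each component of the field can be approximated in $L^1(d\nu_t\,dt)$ by bounded continuous functions. Rational translations act on this set by permuting coordinates. The Markov-Kakutani theorem provides an invariant element.

Under this measure, almost every curve corresponds to a pair $(\Phi,u)$ with $u\in L^2_tH^1_x\cap L^4_{t,x}$ locally in space and time. Since $L^{4/3}_{\rm loc}\subset H^{-1}_{\rm loc}$, the function $u_0-i\int_0^tG_s\,ds$ is continuous in $H^{-1}_{\rm loc}$. It has the coordinates of the curve at every time. Thus it solves (\ref{eq:GP}) and has the required marginals. Invariance under all translations follows by continuity.
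\end{proof}

\begin{lemma}\label{lm:ws}
Let $(\Phi,u)$ be a homogeneous statistical solution with constant $\bE|u_t|^2$, which satisfies (\ref{eq:en}) with $\cE(u_0)$ in place of $\lim_NF_N(\Gamma_N)$. Let $\varphi$ be as in Theorem \ref{thm:main}(iii). Then $u=\varphi$ on $[0,\tau]$ almost surely.
\end{lemma}

\begin{proof}
This is the usual relative energy argument, with $\bE$ in place of the integral over space. Put $\alpha=8\pi a_0$, $\Phi'=\Phi+2\alpha\rho_c$, $n(u)=|u|^2u$ and $v=u-\varphi$. Let
\[
H_t(u)=\bE\big[|\nabla u|^2+\Phi_t'|u|^2+\tfrac\alpha2|u|^4\big].
\]
The equation for $u$ can be paired under $\bE$ with any bounded $C^1$ field $k$ that is jointly translation invariant with $(\Phi,u)$. To see this, test it with $\vartheta k$. The term containing $\nabla\vartheta$ has zero expectation, by translation invariance. In the same way, $\varphi$ conserves $\bE|\varphi|^2$ and satisfies the energy identity. Hence
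\[
H_t(u_t)-H_t(\varphi_t)\le\int_0^t\bE\,\dot\Phi\,(|u|^2-|\varphi|^2)\,ds .
\]
Take $k=i\dot\varphi$. Then $\dot k=(-\Delta+\Phi')\dot\varphi+\alpha n'(\varphi)\dot\varphi+\dot\Phi\varphi$, where the real derivative $n'(\varphi)$ is symmetric. It follows that
\[
\frac d{dt}\,2\Re\bE\,\bar kv=2\Re\bE\,\dot\Phi\bar\varphi v-2\alpha\Re\bE\,\overline{\dot\varphi}\,\big(n(u)-n(\varphi)-n'(\varphi)v\big).
\]
The relative energy
\[
\mathcal R=H_t(u)-H_t(\varphi)-2\Re\bE\,\bar kv=\bE\big[|\nabla v|^2+(\Phi'+\alpha|\varphi|^2)|v|^2+\tfrac\alpha2(|u|^2-|\varphi|^2)^2\big]
\]
therefore satisfies $\mathcal R(t)\le C\int_0^t\bE[|v|^2+|v|^3]\,ds$. Taking $k=\varphi$ and using the conservation of both masses, we also find
\[
\frac d{dt}\,\bE|v|^2=-2\alpha\,\bE\big[(|u|^2-|\varphi|^2)\Im(\bar\varphi v)\big]\lesssim\bE\big[|v|^2+|v|^3\big].
\]
Since $\varphi$ is bounded, $|v|^3\lesssim|v|^2+(|u|^2-|\varphi|^2)^2$. For large $C_1$, the quantity $\mathcal R+C_1\bE|v|^2$ thus controls $\bE[|v|^2+|v|^3]$. By Gronwall's lemma it vanishes.
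\end{proof}

\section{Bounds on the number of close pairs}\label{s:pairs}

\begin{proof}[Proof of Lemma \ref{lm:pairs}]
Let $s_0=c_0/N$. Let $d_i$ be the distance from particle $i$ to its nearest neighbor, and let $\cM_s=\#\{i:d_i\le s\}$. We first show that
\begin{equation}\label{eq:M}
\la\cM_s\ra\lesssim Ns^3\la\cK_\hi+\cV\ra+(s/r)^5\la\cP_{3r}\ra\qquad(s_0\le s\le r).
\end{equation}
The left side equals $\int dX\int{\bf 1}(\operatorname{dist}(x,X)\le s)|\psi_X|^2dx$. Choose a maximal $s$-separated subset of $X$. The balls $B'=B(y,2s)$ around its points cover the domain of integration and have bounded overlap.

Let $[\phi]$ be the mean of $\phi$ over $B(y,s_0)$. The Sobolev-Poincar\'e inequality on $B'$ shows that $[\phi]$ differs from the mean over $B'$ by at most $Cs_0^{-1/2}\|\nabla\phi\|_{L^2(B')}$. Hence $\int_{B'}|\phi-[\phi]|^2\lesssim Ns^3\int_{B'}|\nabla\phi|^2$. We use this for $\psi_X^\hi$, and the mean value theorem for $\psi_X^\lo$. Since $V\ge c_0$ near the origin, $|[\psi_X]|^2\lesssim N\int V_N(x-y)|\psi_X|^2dx$. Therefore
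\[
\int_{B'}|\psi_X|^2\lesssim Ns^3\int_{B'}\big(|\nabla\psi_X^\hi|^2+V_N(x-y)|\psi_X|^2\big)+s^5\sup_{B'}|\nabla\psi_X^\lo|^2 .
\]
Summing over the balls, and using (\ref{eq:first}) and (\ref{eq:lo}), gives (\ref{eq:M}).

Next, we claim that in every configuration and for $s\ge s_0$,
\begin{equation}\label{eq:geom}
\cP_s\lesssim s^3\sum_{i:\,s_0<d_i\le2s}d_i^{-3}+(s/s_0)^3\cP_{s_0}.
\end{equation}
Consider a ball of radius $s$ containing at least two points. All its points have $d_i\le2s$. Suppose that $m_1$ of them have $d_i>s_0$. The balls $B(x_i,d_i/2)$ are disjoint, so $\sum d_i^3\lesssim s^3$, and hence $m_1^2\lesssim s^3\sum d_i^{-3}$, with both sums over these points. Each of the other $m_2$ points has $k_i\ge1$ neighbors within distance $s_0$. Covering the ball by sets of diameter $s_0$ shows that $\sum(k_i+1)^{-1}\lesssim(s/s_0)^3$, and hence $m_2^2\lesssim(s/s_0)^3\sum k_i$. Integrating these bounds over the center of the ball proves (\ref{eq:geom}).

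We decompose the sum in (\ref{eq:geom}) dyadically, and we use (\ref{eq:M}) and $\cP_{s_0}\lesssim N^{-2}\cV$. With Lemma \ref{lm:apri}, we obtain for $s_0\le s\le r/2$
\begin{equation}\label{eq:P}
\la\cP_s\ra\lesssim N^2s^3\log(4s/s_0)\,|\Lambda|+(s/r)^5\la\cP_{3r}\ra .
\end{equation}
Covering balls of radius $3r$ by sets of diameter $s$ gives $\cP_{3r}\lesssim(r/s)^3(\cP_s+\cN)$. We take $s=\varepsilon r$ with a small fixed $\varepsilon$. The resulting term $C\varepsilon^2\la\cP_{3r}\ra$ can be absorbed on the left. This is done first in each sector of fixed particle number, where $\cP_{3r}$ is bounded. We conclude that
\[
\la\cP_{3r}\ra\lesssim(N^2r^3\log N+N)|\Lambda|\lesssim N|\Lambda| .
\]
The other two bounds follow from (\ref{eq:P}) with $s=N^{-2/3}$ and $s=2R/N$.
\end{proof}

\section{Convergence for Gibbs states}\label{s:gibbs}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
The defocusing cubic equation on a three-dimensional torus has global smooth solutions for smooth data. This follows from the local theory in $H^1$ and the persistence of regularity \cite{B}, together with the energy balance. So $\varphi$ exists and is smooth. We cut off $\Phi$ after the time under consideration, so that $\Phi\in\cA$ for some $D$.

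In the thermodynamic limit, $|\Lambda|^{-1}T\log\tr e^{-(\cK+\cN)/T}$ tends to $-f_{\rm ideal}-N\rho_c+o(N)$. The upper bound in (\ref{eq:LY}) therefore gives
\begin{equation}\label{eq:up}
\limsup_{N\to\infty}\limsup_{L\to\infty}F_N(\Gamma)\le\rho_0+4\pi a_0(2-\rho_0^2).
\end{equation}
Suppose that (\ref{eq:g1}) or (\ref{eq:g2}) fails. Then we can choose $N\to\infty$ and $L_N$ such that the corresponding quantity stays away from zero, while $\limsup_NF_N(\Gamma)$ obeys the bound (\ref{eq:up}). We apply Theorem \ref{thm:main}. By part (ii), $\bE|u_0|^2=\rho_0$. Consequently,
\[
\cE(u_0)=\rho_0+4\pi a_0(2-\rho_0^2)+\bE\big[|\nabla u_0|^2+4\pi a_0(|u_0|^2-\rho_0)^2\big].
\]
Also $\cE(u_0)\le\lim_NF_N(\Gamma)$. Hence equality holds, and $u_0=e^{i\beta}\sqrt{\rho_0}$ with a random constant phase $\beta$. The limiting potential is a translate of $\Phi$. By part (iii), $u_t$ is $e^{i\beta}$ times the corresponding translate of $\varphi_t$. This translate of $\varphi_t$ depends continuously on the translate of $\Phi$.

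The pairs (\ref{eq:pair}) converge in law, and $|u_{N,t}|^2$ is uniformly integrable. With (\ref{eq:rep2}), the quantity in (\ref{eq:g2}) thus tends to zero. For the same reason,
\[
\Av_z\E\int_{|y|\le d}\big|u_{N,t}(z+y)\overline{u_{N,t}(z)}-\varphi_t(z+y)\overline{\varphi_t(z)}\big|\,dy\to0 .
\]
It remains to compare $\gamma_t(x;z)/N=\la c_z^*c_x\ra$ with $\E\,u_{N,t}(x)\overline{u_{N,t}(z)}$. By (\ref{eq:tn}), we may replace it by
\[
\la A_z^*A_x\ra=\E\,\zeta(x)\bar\zeta(z)-N^{-1}(j*j)(x-z).
\]
The last term is $O(1/N)$ in $L^1$. We insert $\zeta=g+u_{N,t}$. The term $C_g(x-z)$ is negligible by (\ref{eq:cov}). The covariance operator of $g$ has norm $\lesssim T/N$, so
\[
\int_\Lambda\big|\E\,g(x)\overline{u_{N,t}(z)}\big|^2dx\lesssim\frac TN\,\E|u_{N,t}(z)|^2 .
\]
The two mixed terms are therefore negligible as well. Thus the quantity in (\ref{eq:g1}) also tends to zero along a subsequence. This contradicts the choice of $L_N$.
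\end{proof}

\end{document}
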